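\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,latexsym}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\tq}{\widetilde q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\GK}{GKdim}

\title{Classification of Nichols Algebras of Finite Gelfand--Kirillov Dimension over Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

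\begin{document}
\newtheorem{Proposition}{\quad Proposition}[section]
\newtheorem{Theorem}{\quad Theorem}
\newtheorem{Definition}[Proposition]{\quad Definition}
\newtheorem{Lemma}[Proposition]{\quad Lemma}
\newtheorem{Example}[Proposition]{\quad Example}
\maketitle \addtocounter{section}{-1}
\numberwithin{equation}{section}

\begin{abstract}
We determine all finite dimensional complex Yetter-Drinfeld modules over abelian groups whose Nichols algebras have finite Gelfand--Kirillov dimension. No restriction is placed on the indecomposable summands. The list is built from finite root systems of diagonal type, contragredient Lie superalgebras and their finite dimensional modules, current superalgebras in two odd variables, the Hamiltonian superalgebra $H(6)$, and eight exceptional modules. It contains wild families.

keywords: Quiver Hopf algebra, Nichols algebra, Gelfand--Kirillov dimension, Lie superalgebra
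\end{abstract}

\section*{\bf Introduction}

Cibils and Rosso \cite{CR02} described the graded Hopf algebra structures on the path coalgebra of a quiver whose vertices form a group $G$. The vertices and arrows generate a Hopf subalgebra $\B(V)\#\C G$, the one-type-co-path Hopf algebra. Here $V$ is the Yetter-Drinfeld module spanned by the arrows starting at $1$, and $\B(V)$ is its Nichols algebra. Zhang, Zhang and Chen \cite{ZZC} parametrized these Hopf algebras when $V$ is a sum of one dimensional modules, and found their bases in the quantum weakly commutative case. Over an infinite abelian group $V$ need not be semisimple, and the natural measure of size is the Gelfand--Kirillov dimension. The basic problem \cite[Section 1.2]{AAH} is to find all finite dimensional $V$ over abelian groups with $\GK\B(V)<\infty$.

For semisimple $V$ this problem goes back to Rosso \cite{Ro98}. It was settled by Heckenberger's classification of finite root systems \cite{He09} and a theorem of Angiono and Garc\'{\i}a Iglesias \cite{AG}. Andruskiewitsch, Angiono and Heckenberger \cite{AAH} studied sums of one dimensional modules and Jordan blocks. The other indecomposable summands are called pale blocks. They were treated for $\dim V=3$ in \cite{AAH} and for $\dim V=4$ by Andruskiewitsch, Angiono and Moya Giusti \cite{AAM}, who left the general case open.

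The aim of this paper is to solve the problem in general. The answer is Theorem \ref{T3}. Its main part concerns the modules whose semisimplification has a symmetric braiding. To such a module we attach a Lie superalgebra which controls the Hilbert series of $\B(V)$, and we determine when this Lie superalgebra is finite dimensional. Pale blocks of every dimension occur. They come from Heisenberg superalgebras, from extensions of $\fsl(m|n)$ and $\osp(2|2n)$, from the current superalgebras $\fs\otimes\Lambda(\xi,\eta)$, and from the simple Lie superalgebra $H(6)$.

Our list has members which are excluded by \cite[Theorem 1.3.8]{AAH} and \cite[Table 1]{AAM}, for instance two linked Jordan blocks and four of the eight exceptional modules. For these, Example \ref{ex2} and Lemma \ref{exc} give short proofs which use only semicontinuity and the semisimple case. We do not use the classification results of \cite{AAH,AAM}. We do borrow from them the splitting technique and the method of finding new primitive elements in an associated graded algebra. The passage to Lie superalgebras follows the idea of Etingof and Kazhdan \cite{EK} and uses the construction of \v{S}evera \cite{Se}. The relation of the Jordan and super Jordan planes to $\fsl_2$ and $\osp(1|2)$ was found by Andruskiewitsch and Pe\~na Pollastri (see \cite{AP}).

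In Section \ref{s1} we compare the Nichols algebra with an enveloping algebra. In Section \ref{s2} we classify the finite dimensional Lie superalgebras which arise. In Section \ref{s3} we treat arbitrary modules.

\section{\bf Preliminaries}\label{s0}

We work over $\C$. We write $\N$ for the set of non-negative integers and $\omega$ for any primitive cube root of $1$. For Nichols algebras we refer to \cite{AS02}. Recall that $\dim\B(V)_m$ is the rank of the quantum symmetrizer on $V^{\otimes m}$. We say that $V$ has {\it finite growth} if $\GK\B(V)<\infty$, that is, if these ranks are bounded by a polynomial in $m$.

\begin{Definition}
A {\rm system} consists of a finite dimensional space $V=\bigoplus_{i\in I}V_i$ with all $V_i\ne0$, scalars $q_{ij}\in\C^\times$, and commuting nilpotent operators $N_j$, $j\in I$, preserving every $V_i$. Its braiding is
$$c(x\otimes y)=q_{ij}\,e^{N_i}y\otimes x,\qquad x\in V_i,\ y\in V_j.$$
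\end{Definition}

Every finite dimensional Yetter-Drinfeld module over an abelian group gives a system. Take for $V_i$ its indecomposable summands, of degrees $g_i$, and write the action of $g_i$ on $V_j$ as $q_{ij}e^{N_i}$. Conversely, every system is realized over $\Z^I$. The element systems with characters of \cite{ZZC} correspond to the case where all $N_j$ vanish.

Let $\fu$ be the abelian Lie algebra with basis the symbols $N_j$; it acts on $V$. A system is {\it reduced} if every $V_i$ is an indecomposable $\fu$-module. This can always be arranged by splitting $i$ into several indices with the same scalars and the same operator $N_i$. In a reduced system we call $i$, or $V_i$, a {\it point} if $\dim V_i=1$ and a {\it block} otherwise. A basis vector of a point $j$ is denoted by $x_j$.

We give $V_i$ the degree $\alpha_i$, where the $\alpha_i$ form the standard basis of $\Z^I$. For $\beta=\sum\beta_i\alpha_i$ put $N_\beta=\sum\beta_iN_i$, and extend $q_{ij}$ to a bicharacter $q$ of $\Z^I$. On $V_i\otimes V_j$ we have
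$$c^2=\tq_{ij}\,e^{t_{ij}},\qquad \tq_{ij}=q_{ij}q_{ji},\qquad t_{ij}=N_j\otimes1+1\otimes N_i.$$
Put $t=\bigoplus t_{ij}$. Two indices $i\ne j$ are {\it linked} if $c^2\ne1$ on $V_i\otimes V_j$. This defines the {\it connected components} of $V$, and $\B(V)$ is the tensor product of their Nichols algebras. For $S\subseteq I$, the {\it subsystem} $V_S$ retains only the spaces and operators indexed by $S$. By twisting with a bicharacter, the Hilbert series of $\B(V)$ depends on the $q_{ij}$ only through $q_{ii}$ and $\tq_{ij}$. We describe systems up to such twists.

\begin{Lemma}\label{lim}
Let $c(z)$ be a family of braidings on a fixed space, depending regularly on a point $z$ of an irreducible curve. If uncountably many members have finite growth, then all members do.
\end{Lemma}
{\bf Proof.} Outside a countable set of points $z$, all quantum symmetrizers have their maximal rank. $\Box$

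In particular, finite growth is preserved if we replace each $V_i$ by the direct sum of the factors of a filtration by $\fu$-submodules. It is also preserved if we discard summands. We call the result of these operations a {\it degeneration} of $V$. Note that every block has a non-split subquotient of dimension two.

For $S\subseteq I$, \cite[Proposition 8.6]{HS} gives an isomorphism of graded spaces
\begin{equation}\label{split}
\B(V)\cong\B(W)\otimes\B(V_S),\qquad W=\bigoplus_{j\notin S}W_j,\quad W_j=\ad\B(V_S)(V_j),
\end{equation}
where $W$ is a Yetter-Drinfeld module over $\B(V_S)\#\C\Z^I$.

\begin{Lemma}\label{refl}
Let $k$ be a point with $q_{kk}=-1$, and assume that $N_kV_j=0$ whenever $\tq_{kj}=1$. Put $\alpha_k'=-\alpha_k$. For $j\ne k$ put $\alpha'_j=\alpha_j$ if $\tq_{kj}=1$, and $\alpha'_j=\alpha_j+\alpha_k$ otherwise. Then $V$ has finite growth if and only if the {\rm reflected} system $(V_i,\,q(\alpha_i',\alpha_j'),\,N_{\alpha_j'})$ has.
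\end{Lemma}
{\bf Proof.} Apply (\ref{split}) with $S=\{k\}$ to both systems, obtaining $W$ and $W'$. If $\tq_{kj}=1$, then $\B(V_k)$ acts and coacts trivially on $W_j=V_j$. Otherwise $1-c^2$ is invertible on $V_k\otimes V_j$. Then $W_j=V_j\oplus(\ad x_k)V_j$, and both the action and the coaction identify the second summand with $V_k\otimes V_j$.

By \cite[Theorem 7.1]{HS} there is a braided equivalence from finite dimensional Yetter-Drinfeld modules over $\B(V_k)\#\C\Z^I$ to those over $\B(V_k^*)\#\C\Z^I$, which keeps the underlying module over $\Z^I$ and exchanges action and coaction. In the second case the image of $W_j$ is free over $\B(V_k^*)$ on its space of coinvariants $V_k\otimes V_j$. This determines it, and $W_j'$ has the same description. So $W$ is sent to $W'$, and $\B(W)$ and $\B(W')$ have the same growth. $\Box$

The {\it diagram} of a diagonal braiding has one vertex labelled $q_{ii}$ for each basis vector, and an edge labelled $\tq_{ij}$ whenever $\tq_{ij}\ne1$. By \cite{AG,He06}, such a braiding has finite growth if and only if its root system is finite. Call two vertices {\it twins} if they have the same label $q$, their mutual $\tq$ equals $q^2$, and they are joined in the same way to every other vertex. The following facts are read off from the tables of \cite{He09}.

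\begin{Lemma}\label{diag} A diagram with finite root system has the following properties.

{\rm(i)} A vertex labelled $1$ is isolated.

{\rm(ii)} There is no cycle of length four, with or without chords.

{\rm(iii)} If two vertices have labels $q$, $-q$ and mutual $\tq$ equal to $q^2$, then $q^2=1$.

{\rm(iv)} The label $q$ of a pair of twins is $\pm1$ or $\omega$. If they are joined by edges $r$ to a vertex labelled $p$, then $(q,r,p)$ is $(-1,r,r^{-1})$, $(-1,\omega,-1)$, $(-1,\omega,-\omega)$ or $(\omega,\omega^2,-1)$.

{\rm(v)} Three mutual twins are either isolated, or are the ends of a component of shape $D_4$ with all vertices and edges labelled $-1$.
\end{Lemma}

\section{\bf Nichols algebras and Lie superalgebras}\label{s1}

In this section we compute the Hilbert series of $\B(V)$ when $V$ is {\it classical}, that is, when $\tq_{ij}=1$ for all $i,j$. Then $q_{ii}=\pm1$, and we call $i$ {\it even} or {\it odd} accordingly. After a twist, $V$ is a superspace and $q_{ij}$ is the sign in the super flip $P$.

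Let $\fa$ have basis $p_i$, $i\in I$. Give the even abelian Lie algebra $\h=\fa\oplus\fu$ the symmetric form for which $\fa$ and $\fu$ are isotropic and $(p_i,N_j)=\delta_{ij}$. Let $p_i$ act on $V$ as the projection onto $V_i$. The Casimir element of $\h$ then acts on $V\otimes V$ as $t$.

Define $[v,f]\in\h$ for $v\in V$, $f\in V^*$ by $(h,[v,f])=(hv,f)$. This makes $V^*\oplus\h\oplus V$ a local Lie superalgebra with an invariant form. Let
$$\g=\g(V)=\n^-\oplus\h\oplus\n,\qquad \n=\n(V),$$
be the minimal graded Lie superalgebra with this local part \cite[Section 1.2]{Ka}. The form extends to an even invariant form on $\g$, which is non-degenerate by minimality. The algebras $\n$ and $\n^-$ are generated by $V$ and $V^*$. An element of $\n$ of degree at least two vanishes if and only if it commutes with $V^*$.

The algebra $\g$ is $\Z^I$-graded. Its {\it roots} are the non-zero $\beta$ with $\g_\beta\ne0$, and they lie in $\pm\N^I$. By invariance,
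\begin{equation}\label{br}
[x,y]=(x,y)N_\beta+\sum_j([N_j,x],y)\,p_j,\qquad x\in\g_\beta,\ y\in\g_{-\beta}.
\end{equation}

\begin{Lemma}\label{real}
Let $\fd$ be a Lie superalgebra with an even supersymmetric invariant form, and let $\fd_0$ be a finite dimensional non-degenerate even subalgebra. Let $U,U'$ be $\fd_0$-stable subspaces in duality with $[U,U']\subseteq\fd_0$. Assume that $U\cong V$ in such a way that the Casimir element of $\fd_0$ acts on $U\otimes U$ as $t$. Then $\n(V)_m$ is a quotient of the span of the $m$-fold brackets of elements of $U$.
\end{Lemma}
{\bf Proof.} By invariance and the Jacobi identity, the pairing of $m$-fold brackets from $U$ with $m$-fold brackets from $U'$ is determined by the products $[[u,f],u']$, hence by $t$. So it is the same in $\fd$ and in $\g$. In $\g$ it is non-degenerate. $\Box$

\begin{Lemma}\label{small} There are the following isomorphisms of $\fu$-modules.

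{\rm(i)} $\g_{\alpha_i+\alpha_j}\cong\im t_{ij}$ for $i\ne j$, and $\g_{2\alpha_i}\cong t_{ii}(S^2V_i)$ for odd $i$.

{\rm(ii)} $\g_{\alpha_j+m\alpha_i}\cong\Lambda^m(N_jV_i)$ if $i$ is odd, $N_iV_i=0$ and $j\ne i$ is a point.

{\rm(iii)} $\g_{\alpha_i+\alpha_j+\alpha_k}\cong N_jV_i\otimes N_jV_k$ if $i,j,k$ are distinct, $t_{ik}=0$ and $j$ is a point.
\end{Lemma}
{\bf Proof.} In degree two the pairing is given by $t$ on the super exterior square, which proves (i). In (ii) we have $[V_i,V_i]=0$. By (\ref{br}), an element $f\in V_i^*$ acts on $\Lambda(V_i)x_j$ as contraction with $\pm f\circ N_j$. So the radical of the pairing is the ideal generated by $\ker N_j$. In (iii) we have $[V_i,V_k]=0$, and $[u,[v,x_j]]$ pairs with $[f,[f',x_j^*]]$ to $\pm f(N_ju)f'(N_jv)$. $\Box$

Let $\Omega$ be the Casimir element of $\g$, a formal sum over all degrees.

\begin{Lemma}\label{filt}
There is a decreasing Lie superalgebra filtration $F$ of $\g$ by graded subspaces, finite in each degree, such that $(F^a)^\perp=F^{2-a}$ and $\gr\n$ is generated in degree one. There is another one with $\n^-$ in place of $\n$. For both, $\Omega$ has filtration degree at least $1$.
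\end{Lemma}
{\bf Proof.} The isotropic subalgebras $\fb=\fu\oplus\n$ and $\fb'=\fa\oplus\n^-$ are in duality. Give $\fu$ weight $1$, put $F^aV=\fu^aV$, and take on $\fb$ the Lie filtration generated by these. Choose a basis of $\fb$ adapted to it. Give the element of $\fb'$ dual to a basis vector of weight $w$ the weight $1-w$.

We must show that $([x,y],z)=0$ when the weights of $x,y,z$ have sum greater than $1$. If all three lie in $\fb$, or all in $\fb'$, this follows from isotropy. If exactly two lie in $\fb$, it says that the bracket of $\fb$ is filtered. If exactly two lie in $\fb'$, it says that the cobracket $\delta$ of $\fb$ raises the filtration by $1$. Since $\delta$ is a $1$-cocycle, it suffices to check this on generators. There $\delta(\fu)=0$ and $\delta(v)=\pm(N_i\otimes v-v\otimes N_i)$ for $v\in V_i$.

The second filtration is obtained by exchanging $V$ and $V^*$. $\Box$

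\begin{Theorem}\label{T1}
If $V$ is classical, then $\B(V)\cong U(\n(V))$ as $\N^I$-graded spaces. Consequently $V$ has finite growth if and only if $\dim\g(V)<\infty$, and then $\GK\B(V)$ is the dimension of the even part of $\n(V)$.
\end{Theorem}
{\bf Proof.} Let $M=U(\g)/U(\g)(\h+\n^-)$, identified with $U(\n)$. For either filtration of Lemma \ref{filt}, $M$ is a filtered module and $\gr M=U(\gr\n)$. On a product of two tensor powers of $M$, the element $\Omega$ acts by a finite sum in each degree, commutes with $\g$, and raises the filtration. Hence power series in such operators terminate in each degree.

A Drinfeld associator $\Phi(\Omega_{12},\Omega_{23})$ and the braiding $Pe^{\Omega/2}$ therefore make the tensor powers of $M$ a braided category $\mathcal D$, with no formal parameter. In the same way, the $\N^I$-graded $\h$-supermodules with finite dimensional components, on which $\fa$ acts by the degree and $\fu$ acts nilpotently, form a category $\mathcal C$ with braiding $Pe^{t/2}$. Its associator is trivial because $\h$ is abelian.

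We now follow \cite[Sections 4 and 5]{Se}. The map $1\mapsto1\otimes1$ makes $M$ a cocommutative coalgebra in $\mathcal D$, since $\Omega(1\otimes1)=0$. The functor $E(X)=X/\n X$, with the natural projections $E(X\otimes Y)\to E(X)\otimes E(Y)$, is a braided comonoidal functor $\mathcal D\to\mathcal C$. Indeed, every term of $\Omega$ outside $\h\otimes\h$ has a factor in $\n$.

We have $E(M)=\C$. The coproduct of $M$ induces maps
$$\tau:E((X\otimes M)\otimes Y)\to E(X\otimes M)\otimes E(M\otimes Y).$$
Both sides are identified with $X\otimes Y$ by inserting $1\in M$. Then $\tau$ is the identity plus a map raising the filtration, so it is invertible. Under exactly these hypotheses, \cite[Theorem 1]{Se} says that the coalgebra $H=E(M\otimes M)$ is a Hopf algebra in $\mathcal C$ with product $E(1\otimes\epsilon\otimes1)\tau^{-1}$. Identify $H$ with $U(\n)$ by $u\mapsto[1\otimes u]$. We claim that $H$ is the Nichols algebra of $H_1=V$.

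Use the first filtration. The product of $H$ induces the usual product on $U(\gr\n)$, which is generated in degree one. Hence so is $H$.

Now use the second filtration. Since $\Phi$ has no linear term, the coproduct of $H$ is $\Delta_0+\Delta_1+\Delta_2$, where $\Delta_0$ is the usual coproduct, $\Delta_1$ comes from the linear term of the braiding, and $\Delta_2$ raises the filtration by at least $2$. For $x\in\n$ we have $\Omega(1\otimes x)=\sum\pm e_a\otimes[f^a,x]\cdot1$, with dual bases $e_a$, $f^a$ of $\n$, $\n^-$. Thus $\Delta_1(x)=\pm\frac12\delta_+(x)$, where $\delta_+$ is the transpose of the bracket of $\n^-$.

Let $u\in F^a\setminus F^{a+1}$ be primitive of degree $m\ge2$. Its leading term is primitive in $U(\gr\n)$, so $u\equiv x$ modulo $F^{a+1}$ for some $x\in\n$. Both $\Delta(u)$ and $\Delta_0(u)$ are fixed by $P$. Applying $1-P$ gives $\delta_+(x)\in F^{a+2}$. So the leading term of $x$ is orthogonal to $[\gr\n^-,\gr\n^-]$, which is all of $\gr\n^-$ in degree $-m$. This contradiction proves the claim.

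Finally, $c=Pe^r$ with $r=\sum p_i\otimes N_i$, and $t=r+r_{21}$. Conjugation by $\exp(\frac12\sum_{a<b}r_{ab})$ carries the braid group action of $c$ on $V^{\otimes m}$ to that of $Pe^{t/2}$. Hence $\B(V)\cong H$ as graded spaces. The last assertions follow from the PBW theorem. Note that if $\dim\n=\infty$, then $\n_m\ne0$ for all $m\ge1$, so the Hilbert series dominates $\prod_m(1+z^m)$. $\Box$

\section{\bf Classical systems of finite growth}\label{s2}

In this section we determine when $\g(V)$ is finite dimensional. All systems are classical.

\subsection{The list}

Let $A=(a_{ij})$ be a square matrix whose indices have parities, with rows scaled so that $a_{ii}\in\{0,2\}$. Let $\fs(A)$ be the contragredient Lie superalgebra with generators satisfying $[e_i,f_j]=\delta_{ij}h_i$ and $[h_i,e_j]=a_{ij}e_j$. A vector $(\lambda_i)$ is {\it dominant} if the simple module with {\it lowest} weight $h_i\mapsto\lambda_i$ is finite dimensional.

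We call $A$ {\it basic} if it is the Cartan matrix, for some choice of simple roots, of a simple Lie algebra or of $\fsl(m|n)$ with $m+n\ge3$, $\osp(m|2n)$, $D(2,1;\alpha)$ with $\alpha\ne0,-1$, $F(4)$ or $G(3)$. Draw an arrow $i\to j$ when $a_{ij}\ne0$. By \cite[Section 2.5]{Ka} (see also \cite{vdL,HoS}), a non-zero matrix with strongly connected graph has $\dim\fs(A)<\infty$ if and only if it is basic. The dominant vectors of basic matrices are known, by \cite[Section 5.2]{Ka} and odd reflections. We need in particular the matrix
$$A_*=\begin{pmatrix}0&-1&0\\-1&2&-1\\0&-1&0\end{pmatrix}$$
of $\fsl(2|2)$. Its indices are $0,1,0'$, and only $1$ is even.

\begin{Lemma}\label{basic} Let $A$ be basic.

{\rm(i)} If $A$ has two equal columns, then $A=A_*$.

{\rm(ii)} If $a_{jj}=0$ and the $j$-th column is dominant, then $A$ has type $\fsl(m|n)$ or $\osp(2|2n)$, and $j$ is its only odd index.

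{\rm(iii)} If $A$ has an odd index, then all generators act by zero on any module concentrated in one parity.

{\rm(iv)} For $A_*$, the even root $\alpha_0+\alpha_1+\alpha_{0'}$ has coroot $-(h_0+h_1+h_{0'})$. A vector $\lambda$ is dominant if and only if $\lambda_1$ and $r-\lambda_0-\lambda_1-\lambda_{0'}$ lie in $-\N$, where $r$ is the number of non-zero entries among $\lambda_0,\lambda_{0'}$.
\end{Lemma}
{\bf Proof.} (i) Only the type $\fsl(n|n)$ is singular, and its kernel is spanned by $\sum\varepsilon_a-\sum\delta_b$. This is a difference of two simple roots only for the orders $\varepsilon\delta\delta\varepsilon$ and $\delta\varepsilon\varepsilon\delta$.

(ii) The positive root $\alpha_j$ must be non-positive on all positive even coroots. This is impossible if the even roots span the space of roots, which leaves the two stated types. In them $\alpha_j$ must be $\varepsilon_m-\delta_1$ or $\delta_n-\varepsilon_1$, respectively $\pm\varepsilon-\delta_1$. If such a root is simple, there is no other odd simple root.

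(iii) The odd generators act by zero. If $e_i,f_i$ act by zero, so does $h_i$, and so do $e_j,f_j$ whenever $i\to j$.

(iv) The coroot is computed with diagonal matrices. The two conditions express integrability for the two even roots; the second root is simple after the odd reflections at $0$ and $0'$. $\Box$

A matrix is {\it admissible} if it arises as follows from a direct sum of basic matrices, called its {\it summands}. Choose some summands of type $\fsl(2|1)$ having one odd index $j$ and one even index $l$. For each of them choose a summand $\{i\}$ of type $\fsl_2$, and change $a_{ij}$ from $0$ to $-1$. We call the chosen summands $\{j,l\}$ {\it grafted}.

If $r$ summands are grafted on $i$, the corresponding algebra is $\fsl_2\ltimes\mathfrak{psl}(2|2)^r$, with $\fsl_2$ acting by outer derivations. So $\fs(A)$ is finite dimensional. The outer $\fsl_2$ preserves the triangular decomposition of $\mathfrak{psl}(2|2)$ given by $A_*$ and kills its Cartan subalgebra, so it acts on all simple lowest weight modules. Hence dominance for this algebra means that $\lambda_i\in-\N$ and that each $(\lambda_j,\lambda_l,\lambda_j)$ is dominant for $A_*$.

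An index is {\it distinguished} if it is the only odd index of a summand of type $\fsl(m|n)$ or $\osp(2|2n)$ which is not grafted. A summand is {\it even} if it has no odd index.

In a reduced system, call a block $i$ {\it inert} if $N_jV_i=0$ for all blocks $j$, including $j=i$. Otherwise call it {\it active}.

\begin{Definition}\label{std} A reduced classical system is {\rm standard} if the following hold.

{\rm(A)} There are an admissible matrix $A$, indexed by the active blocks, and non-zero operators $s_i$ on $V_i$ with $N_j|_{V_i}=a_{ij}s_i$ for all active $i,j$. Every active $i$ satisfies $\fu^2V_i=0$ and one of the following:

\quad{\rm(A1)} $\dim V_i=2$. In this case define $a_{ij}$ for all $j\in I$ by $N_j|_{V_i}=a_{ij}s_i$.

\quad{\rm(A2)} $i$ is distinguished, $\dim V_i\ge3$, $\rk s_i=1$ and $\fu(\ker s_i)\subseteq\im s_i$.

\quad{\rm(A3)} $i$ is distinguished in a summand $\fsl(2|1)$, $\dim V_i=4$ and $\rk s_i=2$.

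{\rm(B)} Every inert block $i$ is odd. If $N_iV_l\ne0$, then $l$ lies in an even summand of $A$ and $a_{li}\in-\N$.

{\rm(C)} Let $i$ be inert with $\fu^2V_i\ne0$. Then $N_i=0$ on $V$, and the set of $j$ with $\fu N_jV_i\ne0$ is a disjoint union of sets of points, called {\rm clusters}. For each cluster $Q$ there are an operator $\sigma$ of rank one on $V_i$ and a symmetric matrix $(b_{jk})_{j,k\in Q}$ such that, on $V_i$,
$$\rk N_j=2,\qquad N_jN_k=b_{jk}\sigma,\qquad N_jN_l=0\qquad(j,k\in Q,\ l\notin Q).$$
Up to scaling of rows, $(b_{jk})$ is basic for the parities opposite to those of the points. The operators $N_j$, $j\in Q$, vanish on all blocks other than $V_i$.

{\rm(D)} Let $j$ be a point and $C$ a connected component of $A$. If all blocks in $C$ have type {\rm(A1)}, then $(a_{ij})_{i\in C}$ is dominant. Otherwise $a_{lj}\in-\N$ for all even $l\in C$. If $C=\{i,l\}$ with $i$ of type {\rm(A3)}, then moreover
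\begin{equation}\label{dom}
\tau_j-a_{lj}+\rk(N_j|_{V_i})\in-\N,
\end{equation}
where $\tau_jN_l$ is the trace of $N_j$ on the free $\C[N_l]/(N_l^2)$-module $V_i$.
\end{Definition}

The {\it Hamiltonian system} consists of an odd block $V_0=\C[x,y]/(x^2,y^2)$, an even block $V_1=\C[s]/(s^2)$ and an odd point $V_2$, with
$$(N_0,N_1,N_2)=(0,\,x,\,y-x)\ \hbox{ on }V_0,\qquad (N_0,N_1,N_2)=(-s,\,2s,\,0)\ \hbox{ on }V_1.$$

\begin{Theorem}\label{T2}
A reduced connected classical system has finite growth if and only if it is standard or Hamiltonian.
\end{Theorem}

\subsection{Real roots and models}

A root $\beta$ is {\it real} if $N_\beta$ acts non-trivially on $\g_\beta$.

\begin{Lemma}\label{roots} Assume that $\dim\g<\infty$.

{\rm(i)} If $\beta$ is an even root which is not real, then $\fu$ kills $\g_\beta$.

{\rm(ii)} If $\beta$ is real, then $\dim\g_\beta=2$. Write $N_\gamma=\frac12\la\gamma,\beta^\vee\ra N_\beta$ on $\g_\beta$. Then $\la\gamma,\beta^\vee\ra$ is an integer, and it is even if $\beta$ is odd. The reflection $\gamma\mapsto\gamma-\la\gamma,\beta^\vee\ra\beta$ preserves the roots and their multiplicities.

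{\rm(iii)} There is a Euclidean inner product with $\la\gamma,\beta^\vee\ra=2(\gamma,\beta)/(\beta,\beta)$ for all real $\beta$.

{\rm(iv)} Let $\beta,\gamma$ be positive roots, each involving some $\alpha_i$ which the other does not. If $\beta$ is real, then $\la\gamma,\beta^\vee\ra\le0$. If $\alpha_i$ is real and $j$ is linked to $i$, then $\la\alpha_j,\alpha_i^\vee\ra<0$.
\end{Lemma}
{\bf Proof.} Let $\beta$ be even, $x\in\g_\beta$ and $y\in\g_{-\beta}$. By (\ref{br}), the only eigenvalue of $[x,y]$ on $\g_\gamma$ is $([N_\gamma,x],y)$. The trace of $[x,y]$ on $\bigoplus_m\g_{\alpha_j+m\beta}$ is zero. Hence every $N_j$ is a multiple of $N_\beta$ on $\g_\beta$. This proves (i).

If $\beta$ is also real, choose $x,y$ such that $[x,y]$ is not nilpotent on $\g_\beta$. Then $x$ lies outside the radical of the graded Lie algebra $\bigoplus_m\g_{m\beta}$. So a graded Levi subalgebra contains an $\fsl_2$-triple with $e\in\g_\beta$ and $f\in\g_{-\beta}$. By $\fsl_2$-theory, $\g_\beta=[\h,e]=\C e+\C[N_\beta,e]$. The element $[e,f]$ has eigenvalue $\la\gamma,\beta^\vee\ra$ on $\g_\gamma$, and (ii) follows for even $\beta$.

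Let $\beta$ be odd and real. By Lemmas \ref{real} and \ref{small}(i), $N_\beta(S^2\g_\beta)$ is a subquotient of $\g_{2\beta}$, and $N_\beta$ is non-zero on it. So $2\beta$ is real and $N_\beta$ has rank at most two on $S^2\g_\beta$. This forces $\dim\g_\beta=2$, and then $\la\gamma,\beta^\vee\ra=2\la\gamma,(2\beta)^\vee\ra$.

The reflections permute a finite spanning set, so they generate a finite group. This gives (iii). Part (iv) holds because no root has coefficients of both signs; for its second assertion reflect the root $\alpha_i+\alpha_j$. $\Box$

Now let $V$ be any classical system with $\fu^2V=0$. Write $V_i=T_i\oplus S_i$ with $\fu V_i\subseteq S_i$ and $\fu S_i=0$, taking $S_i=0$ for points. A {\it model} of $V$ is a Lie superalgebra $\fk$ graded by $\Z^I$, with finite dimensional components and degrees in $\pm\N^I$, such that $\fk_0=\fa$ acts by the degree and
$$\fk_{\alpha_i}=T_i,\qquad\fk_{-\alpha_i}=S_i^*,\qquad[u,\varphi]=\sum_j\varphi(N_ju)\,p_j\quad(u\in T_i,\ \varphi\in S_i^*).$$
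The {\it minimal model} is the minimal graded Lie superalgebra with this local part. Let $B$ be the set of indices which are not points, and let $\fk_B$ be the part of the minimal model with degrees in $\Z^B$. For a point $j$, let $L_j$ be the simple $\fk_B$-module of lowest weight $\alpha_j$.

\begin{Lemma}\label{model} Assume that $\fu^2V=0$.

{\rm(i)} If $V$ has a finite dimensional model, then it has finite growth.

{\rm(ii)} The minimal model is a quotient of $\g$, by a map which is the identity on $\fa$ and kills $\fu$.

{\rm(iii)} $\n(V)\cong\n(V_B)\oplus\bigoplus_{j\notin B}L_j$ as graded spaces.
\end{Lemma}
{\bf Proof.} For a model $\fk$ form $\fd=\fk\ltimes\fk^*$, with the graded dual and the natural form. Its degree zero part $\fa\oplus\fa^*$ is $\h$, with $N_j=\alpha_j$. Its part of degree $\alpha_i$ is $T_i\oplus S_i$. There $\alpha_j$ acts as $N_j$, after a possible change of sign on $S_i$. So $\fd$ and $\g$ have the same local part. The subalgebra $\fd'$ generated by it maps onto $\g$, with kernel in degrees of absolute value at least two. This proves (i).

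If $\fk$ is minimal, then $\fd'$ also maps onto $\fk$, and the image of that kernel is zero by minimality. This proves (ii). For (iii), the model $\fk_B\ltimes\bigoplus L_j$ with $\bigoplus L_j$ abelian gives the upper bound, and (ii) gives the lower bound. $\Box$

The next lemma is close to the results of Hoyt and Serganova \cite{HoS} on contragredient superalgebras which are not simple.

\begin{Lemma}\label{two}
Let $V$ be reduced of finite growth, with all blocks of dimension two, and write $N_j|_{V_i}=a_{ij}s_i$. Then the matrix of the active blocks is admissible, and {\rm(B)} and {\rm(D)} hold. If $j$ is active with $a_{jj}=0$, and some point has the same operator as $j$, then $j$ is distinguished.
\end{Lemma}
{\bf Proof.} The minimal model $\fk$ is finite dimensional. For each block it contains generators $e_i,f_i$ with $h_i=\sum_ja_{ij}p_j\ne0$. Hence a strongly connected component of the graph of the blocks is either basic, or is a single index with $a_{jj}=0$. In the latter case $j$ is odd, by Lemma \ref{roots}(i).

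Suppose that a block $j$ receives an arrow from another component, and let $C$ be the union of all other components with an arrow to $j$. Then $a_{ji}=0$ for $i\in C$, and so $a_{jj}=0$ by Lemma \ref{roots}(iv). Let $L$ and $L'$ be the modules generated from $e_j$ and $f_j$ by the generators indexed by $C$. The module $L\otimes L'$ is generated by $e_j\otimes f_j$, and $h_j$ is invariant. So the bracket is an invariant pairing $L\otimes L'\to\C h_j$.

Let $\bar L$ be the quotient of $L$ by the radical. Every component in $C$ acts non-trivially on it. Choose homogeneous $x_\mu\in L$ lifting a basis of $\bar L$, and $y_\mu\in L'$ with $[x_\mu,y_\nu]=\delta_{\mu\nu}h_j$. The element $h_j$ commutes with them and is not ad-nilpotent. Therefore all $x_\mu$ are odd. By the argument of Lemma \ref{basic}(iii), all indices in $C$ are even. In particular, a component $\{i\}$ with $a_{ii}=0$ sends no arrow to a block, so it is inert. Together with Lemma \ref{roots}(iv) this proves (B).

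Suppose further that $j$ is active, with component $C'$. Replace $e_j,f_j$ by all the $x_\mu,y_\mu$. With the other generators of $C'$, they satisfy the Chevalley relations of the matrix of $C'$ with the index $j$ repeated $\dim\bar L\ge2$ times. That matrix is therefore basic, and it equals $A_*$ by Lemma \ref{basic}(i). So $\dim\bar L=2$, and $C'$ is a summand $\fsl(2|1)$ grafted on $C$. Thus the matrix is admissible.

Condition (D) follows from Lemma \ref{model}(iii). The last assertion follows from Lemma \ref{basic}(ii), applied to the summand of $j$ or, if that is grafted, to $A_*$. $\Box$

\begin{Lemma}\label{four}
Let $V$ have finite growth. Let $V_0$ be odd of dimension $4$ with $N_0V_0=0$, and let $1$ be an even block with $a_{10}=-1$, where $a_{1j}=\la\alpha_j,\alpha_1^\vee\ra$. Assume that $x=N_1|_{V_0}$ has rank two and square zero. Then $\gamma=2\alpha_0+\alpha_1$ is real, and
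$$\la\alpha_j,\gamma^\vee\ra=\tau_j-a_{1j}\qquad(j\in I),$$
where $\tau_jx$ is the trace of $N_j$ on $V_0$ over $\C[x]/(x^2)$. Every point $j$ satisfies {\rm(\ref{dom})}.
\end{Lemma}
{\bf Proof.} The subsystem on $\{0,1\}$ splits into three blocks with matrix $A_*$. By (\ref{br}) and Lemmas \ref{model}(ii) and \ref{basic}(iv), $\gamma$ is real, and the formula holds whenever $N_j|_{V_0}$ is $x$ times a diagonal matrix.

The Lie algebra of endomorphisms of this subsystem acts on $\g_\gamma$ through the centralizer of $N_\gamma$, which is abelian. So the action of its summand $\mathfrak{gl}_2(\C[x]/(x^2))$ factors through the trace. The formula follows in general. In particular $\la\alpha_0,\gamma^\vee\ra=1$.

For a point $j$, the degree $\alpha_j+r\alpha_0$ with $r=\rk(N_j|_{V_0})$ is a root by Lemma \ref{small}(ii). Lemma \ref{roots}(iv) now gives (\ref{dom}). $\Box$

\subsection{Proof of Theorem \ref{T2}: necessity}

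Let $V$ be reduced, connected and of finite growth. By Lemma \ref{roots}, every even block $i$ has dimension two and $\alpha_i$ is real. A block of dimension at least three is odd and is killed by its own operator. Let $V_0$ be such a block, and put $Z_j=N_jV_0$. We describe $V_0$ in several steps.

(i) {\it If $\fu Z_j\ne0$, then $\dim Z_j=2$.} By degeneration we may assume that $j$ is a point. By Lemma \ref{small}(ii), one of $Z_j$ and $\Lambda^2Z_j$ is an even root space. If $\dim Z_j\ge3$, both are non-trivial $\fu$-modules of dimension at least three, contrary to Lemma \ref{roots}.

(ii) {\it $V_0$ is not linked to an odd block $j$.} Otherwise $\im t_{0j}$ is an even root space. If $N_0V_j\ne0$, it has dimension at least $\dim V_0\ge3$, so $\fu$ kills it. Then
$$0=N_0t_{0j}=N_j\otimes N_0+1\otimes N_0^2,$$
whence $Z_j=0$. But then $\im t_{0j}=V_0\otimes N_0V_j$, which $\fu$ does not kill. If $N_0V_j=0$, then $\im t_{0j}=Z_j\otimes V_j$ is non-trivial, so $\alpha_0+\alpha_j$ is real. It follows that $\dim Z_j=1$, that $\alpha_j$ is real and that $\la\alpha_0,\alpha_j^\vee\ra=0$. This contradicts Lemma \ref{roots}(iv).

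(iii) {\it Let $j$ be an even block with $Z_j\ne0$. Then $a_{j0}=-1$ and $N_j^2V_0=0$. Either $\dim Z_j=1$, or $\dim Z_j=2$ and $\dim V_0=4$.} Work in the subsystem on $\{0,j\}$, and degenerate $V_0$ to a block of dimension two and a point. Lemma \ref{two} shows that the matrix has type $\fsl(2|1)$, so $a_{j0}=-1$. By reflection in $\alpha_j$,
$$\dim V_0=\rk t_{0j}=\dim V_0+\rk(N_j^2|_{V_0}).$$
So $V_0$ splits in this subsystem into $\dim Z_j$ blocks of dimension two and some points. If there are at least two blocks, the matrix is $A_*$ by Lemma \ref{basic}(i), and then there is no point by Lemma \ref{two}.

(iv) {\it If $\fu Z_1\ne0$ for a block $1$, then $V$ is Hamiltonian.} By (ii) and (iii), Lemma \ref{four} applies. First degenerate all blocks other than $0,1$ to points. Let $k$ be a point with $xN_k\ne0$ on $V_0$. By (i), $N_k$ has rank two on $V_0$. In a suitable basis over $\C[x]/(x^2)$ it is therefore
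$\left(\begin{smallmatrix}0&0\\1&\tau_kx\end{smallmatrix}\right)$, and $N_k^2=\tau_kxN_k$.

By (\ref{dom}), $\tau_k\le a_{1k}-2\le-2$. Hence $\beta_k=\alpha_0+\alpha_k$, whose root space is $Z_k$, is real, with
$$\la\alpha_1,\beta_k^\vee\ra=\la\gamma,\beta_k^\vee\ra=2/\tau_k.$$
Lemma \ref{roots}(ii) forces $\tau_k=-2$, $a_{1k}=0$, and $k$ odd. With $y=N_k+x$, the subsystem on $\{0,1,k\}$ is Hamiltonian. Moreover $\la\beta_k,\alpha_1^\vee\ra=\la\beta_k,\gamma^\vee\ra=-1$ and $\la\alpha_1,\gamma^\vee\ra=0$.

Suppose that $l$ is a second point with $xN_l\ne0$. Then $(\beta_k,\beta_l)\le0$ by Lemma \ref{roots}(iv). So $\alpha_1+\gamma+\beta_k+\beta_l$ has non-positive inner product with each of its four summands, which is impossible.

Thus every point $l\ne k$ has $N_l=\lambda x+\nu xy$ on $V_0$ for some $\lambda,\nu$. Then $\tau_l=2\lambda$ and $\la\alpha_l,\beta_k^\vee\ra=-\lambda$, so $\lambda\ge0$. Now (\ref{dom}) gives $N_l=0$ on $V_0\oplus V_1$.

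It follows that, in the original system, $k$ is a point and every $N_l$ with $l\notin\{0,1,k\}$ kills $V_0\oplus V_1$. So $\alpha_l$ is fixed by the reflections in $\alpha_1,\gamma,\beta_k$. The group they generate has no non-zero fixed vector in the span of $\alpha_0,\alpha_1,\alpha_k$. Hence it moves each of these three roots $\alpha$ to a negative root, and $\alpha_l+\alpha$ is not a root. By connectedness, $I=\{0,1,k\}$.

From now on assume that $V$ is not Hamiltonian. Then $\fu Z_j=0$ for all blocks $j$.

(v) {\it If $\fu^2V_0\ne0$, then $V_0$ is inert and {\rm(C)} holds.} Let $j$ be a point with $\fu Z_j\ne0$. By (i), there is an operator $\sigma_j$ of rank one such that $N_kN_j=b_{jk}\sigma_j$ on $V_0$ for all $k$. If $b_{jk}\ne0$, then $k$ is a point of the same kind and $b_{jk}\sigma_j=b_{kj}\sigma_k$. Let $Q$ be a connected class of this relation. After rescaling, $\sigma_j$ is independent of $j\in Q$ and $b$ is symmetric.

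The roots $\beta_j=\alpha_0+\alpha_j$, $j\in Q$, have root spaces $Z_j$, and their differences are not roots. By Lemma \ref{real} they define a system of finite growth with matrix $b$. So $b$ is basic.

If some $b_{jj}\ne0$, put $\beta=\beta_j$. Otherwise put $\beta=\beta_j+\beta_k$ with $b_{jk}\ne0$. By Lemmas \ref{real}, \ref{small}(i) and \ref{roots}(ii), $\beta$ is real and $\g_\beta$ is $Z_j$ or a submodule of $Z_j\otimes Z_k$. Hence $(\alpha_i,\beta)=0$ for every block $i$. An even block $i$ linked to $V_0$ would have $(\beta,\alpha_i)<0$ by Lemma \ref{roots}(iv). With (ii), this shows that $V_0$ is linked to no block.

Suppose that $N_jV_i\ne0$ for some $j\in Q$ and some block $i\ne0$. Then $\g_{\beta_j+\alpha_i}\cong Z_j\otimes N_jV_i$ by Lemma \ref{small}(iii). One of $\beta_j$ and $\beta_j+\alpha_i$ is even, hence real. In either case $b_{jj}\ne0$. So both roots are real and $\dim N_jV_i=1$. But then $N_i$ kills both root spaces, and $\alpha_i$ is orthogonal to $\beta_j$ and to $\beta_j+\alpha_i$. This contradiction completes (C).

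(vi) {\it If $V_0$ is active, the operators of all blocks on $V_0$ are multiples of one operator $s_0$.} By (v), $\fu^2V_0=0$. By (ii), it suffices to consider the subsystem formed by $0$ and the even blocks. Let $u\in V_0$ and $\varphi\in V_0^*$ give a non-zero row $(\varphi(N_ju))_j$. We can degenerate $V_0$ to a block of dimension two with this row, and a point. By Lemma \ref{two} this block is distinguished. So the row is supported exactly on the $j$ with $a_{j0}\ne0$, and there it is proportional to $(1)$ or to $(1,-1)$. Thus all these rows are proportional.

(vii) {\it Conclusion.} Degenerate every block to a non-split subquotient of dimension two and some points. For an active block choose a subquotient on which $s_i\ne0$. Lemma \ref{two} shows that $A$ is admissible, that (B) holds, and that every active block $V_0$ of dimension at least three is distinguished.

If $\rk s_0\ge2$, then (iii) and Lemma \ref{basic}(i) give (A3). Let $\rk s_0=1$, and suppose that $N_k(\ker s_0)\not\subseteq\im s_0$ for a point $k$. Discard the other points. Then $V_0$ has a subquotient $\C^2\oplus\C^2$ on which the operators map the first summand to the second by
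$$s_0=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad N_k=\begin{pmatrix}*&*\\ *&1\end{pmatrix}.$$
Row and column operations which preserve $s_0$ make $N_k$ diagonal. This produces an inert block whose operator $N_0$ acts non-trivially on a summand which is not even, contrary to (B). So (A2) holds. Finally (D) follows from Lemmas \ref{two}, \ref{roots}(iv) and \ref{four}. $\Box$

\subsection{Proof of Theorem \ref{T2}: sufficiency}

(i) {\it The Hamiltonian system.} Give the Grassmann algebra on $\xi_a,\eta_a$, $a=1,2,3$, the Poisson bracket for which $h_a=\xi_a\eta_a$ acts on $\xi_b,\eta_b$ with weights $\pm\varepsilon_b(h_a)=\pm\delta_{ab}$. Let $H(6)$ be the span of the monomials of degree at most five, modulo constants. The coefficient of $h_1h_2h_3$ in a product is a non-degenerate invariant form on it.

The zero weight space is spanned by the $h_a$ and the dual elements $h_2h_3$, $h_1h_3$, $h_1h_2$, which we identify with $\varepsilon_1,\varepsilon_2,\varepsilon_3$. On an element of weight $\mu$, the element $h_ah_b$ acts as multiplication by $\mu_ah_b+\mu_bh_a$. Take
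$$\alpha_0=\varepsilon_3,\qquad\alpha_1=\varepsilon_2-\varepsilon_3,\qquad\alpha_2=\varepsilon_1-\varepsilon_2-\varepsilon_3.$$
Their differences are not weights. Their weight spaces are $\xi_3\C[h_1,h_2]$, $\xi_2\eta_3\C[h_1]$ and $\C\xi_1\eta_2\eta_3$. These form the Hamiltonian system, with $x=h_1$, $y=h_2$ and $s=-h_1$. Now apply Lemma \ref{real}.

(ii) {\it Standard systems with $\fu^2V=0$.} By Lemma \ref{model}(iii) we may keep a single point $j$; if there is none, add one with $N_j=0$. The module $L_j$ is a quotient of the tensor product of the corresponding modules for the connected components of $V_B$. So we may assume that $V_B$ is connected. Let $\fs$ be $\fs(A)$ with its Cartan subalgebra replaced by $\fa$. There are three cases.

First suppose that all active blocks have type (A1). Write $L(\alpha)$ for the simple $\fs$-module of lowest weight $\alpha$. For inert $i$, (B) shows that $L(\alpha_i)$ is finite dimensional and purely odd. Put
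$$M=\bigoplus_{i\ {\rm inert}}L(\alpha_i)\otimes T_i,\qquad M'=\bigoplus_{i\ {\rm inert}}L(\alpha_i)^*\otimes S_i^*,$$
where $T_i$ and $S_i^*$ serve as multiplicity spaces. Make $\fs\oplus M\oplus M'$ a Lie superalgebra by
$$[M,M]=[M',M']=0,\qquad[x\otimes u,\,y\otimes\varphi]=y(x)\,\varphi(N_ju)\,p_j.$$
The module $\Lambda(M)\otimes L(\alpha_j)$ induced from $\fs\oplus M'$ is finite dimensional by (D). Adjoining it as an abelian ideal gives a finite dimensional model.

Next suppose that $V_0$ has type (A2). Choose $e\in T_0$ and $f\in S_0^*$ with $f(s_0e)=1$ as the odd generators of $\fs$. Put $T'=T_0\cap\ker s_0$ and $S'=\{\varphi\in S_0^*\mid\varphi s_0=0\}$. The degree in $\alpha_0$ gives $\fs=\fs_{-1}\oplus\fs_0\oplus\fs_1$.

Let $K^\pm$ be the $\fs$-module coinduced from the trivial module of $\fs_0\oplus\fs_{\pm1}$. It is finite dimensional. Its degree zero part is spanned by an invariant $1$. The parts of degree $\pm\alpha_0$ are spanned by $e'\in K^+$ and $f'\in K^-$ with $fe'=1$ and $ef'=1$. Form the semidirect product of $\fs$ with the abelian ideal $K=(K^+\otimes T')\oplus(K^-\otimes S')$, and impose the central relations
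$$1\otimes u=f(N_ju)\,p_j,\qquad1\otimes\varphi=\varphi(N_je)\,p_j.$$
Since $\varphi(N_ju)=0$ for $u\in T'$ and $\varphi\in S'$ by (A2), this algebra has the brackets required of a model.

Let $2\rho_1$ be the sum of the weights of $\fs_1$; it vanishes on the even coroots. By (D), there is a finite dimensional simple $\fs_0$-module of lowest weight $\alpha_j+2\rho_1$. Let the components of $K$ of non-zero degree act on it by zero, and induce from $\fs_0+K$. As $\fs_{\pm1}$ are odd, the induced module is finite dimensional. Its lowest weight is $\alpha_j$, with multiplicity one. Adjoining it gives a finite dimensional model.

Finally suppose that $V_0$ has type (A3), with even neighbour $l$. Put $X=N_l^{-1}N_j$, an operator on $T_0$ with trace $\tau_j$. If $X$ is diagonalizable, then $V_0$ splits and the matrix becomes $A_*$. By Lemma \ref{basic}(iv), condition (\ref{dom}) puts us in the first case. Otherwise $X$ has a double eigenvalue, which is non-zero by (\ref{dom}). Then $X$ is a limit of invertible diagonalizable operators with the same trace, and Lemma \ref{lim} applies.

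(iii) {\it A block $V_0$ with one cluster $Q$, and no other indices.} Let $\fs$ be the contragredient Lie superalgebra of $b$, taken with a non-degenerate invariant form. Its Cartan subalgebra $\mathfrak t$ contains linearly independent elements $H_j$, dual to the simple roots, with $(H_j,H_k)=b_{jk}$.

The Berezin integral gives an invariant form on $\mathfrak m=\fs\otimes\Lambda(\xi,\eta)$. It is preserved by the algebra $\mathfrak e$ spanned by $\partial_\xi$, $\partial_\eta$ and $D=\xi\partial_\xi-\eta\partial_\eta$. Let $\fd=\mathfrak e\oplus\mathfrak m\oplus\mathfrak e^*$ be the double extension \cite{MR,BB}. Thus $\mathfrak e$ acts naturally, and the bracket of $m,m'\in\mathfrak m$ acquires the component $\partial\mapsto\pm(\partial m,m')$ in $\mathfrak e^*$.

Give $\xi,\eta,e_j$ the degrees $\alpha_0,-\alpha_0,\alpha_0+\alpha_j$. Then $\fd_0$ is the sum of $\mathfrak t\oplus\C D$ and its dual $\mathfrak t\,\xi\eta\oplus\C D^*$. Also
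$$\fd_{\alpha_j}=\C e_j\eta,\qquad\fd_{\alpha_0}=\C\partial_\eta\oplus\mathfrak t\,\xi\oplus\C\partial_\xi^*.$$
The element $N_0=D^*$ is central. Up to signs independent of $j$, the element $N_j=H_j\xi\eta-D^*$ sends $\partial_\eta$ to $H_j\xi$ and $H\xi$ to $(H_j,H)\partial_\xi^*$. By Lemma \ref{real}, this system has finite growth.

For the given $V_0$, write $\sigma=v\otimes\varphi$. By (C), the $N_j$ kill $v$, map $V_0$ into $\ker\varphi$, and act on $\ker\varphi$ by $w\mapsto\psi_j(w)v$ for some linear forms $\psi_j$. If $\varphi(u)=1$ and $z_j=N_ju$, then $\psi_k(z_j)=b_{jk}$.

Add to $V_0$ a trivial module with basis $w_j,w_j'$, $j\in Q$, and replace $z_j,\psi_j$ by $z_j+\epsilon w_j$, $\psi_j+\epsilon w_j'^{\,*}$. For $\epsilon\ne0$ these are linearly independent families in $\ker\varphi/\C v$ and its dual, still with pairing $b$. So the module is the direct sum of $\fd_{\alpha_0}$ and a trivial module, which contributes only unlinked points. Lemma \ref{lim} gives finite growth at $\epsilon=0$.

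(iv) {\it The general case.} For a point $j$ put $L_j=\ad U(\n(V_B))(x_j)$. Let $j$ lie in a cluster $Q$ of $V_0$, and let $l\notin Q$ be a point. Then $L_j\cong\Lambda(N_jV_0)$. We show by induction on $m$ that $[y,x_l]=0$ for $y\in L_j$ of degree $\alpha_j+m\alpha_0$.

The element $[y,x_l]$ commutes with $V_0^*$ by induction. It commutes with $x_l^*$ because $N_l$ kills $L_j$. Finally $[x_j^*,y]$ lies in $\C N_j+N_jV_0$, which commutes with $x_l$ since $N_lN_jV_0=0$. So $[y,x_l]$ commutes with $V^*$ and vanishes. It follows that $[L_j,L_l]=0$.

Let $V^\circ$ be the subsystem obtained by deleting all clusters. We conclude that
\begin{equation}\label{sum}
\n(V)=\n(V^\circ)\oplus\bigoplus_Q\n_Q,
\end{equation}
where $\n_Q$ is generated by the $L_j$ with $j\in Q$. The first summand is finite dimensional by (ii), and the others by (iii). $\Box$

\section{\bf Arbitrary systems of finite growth}\label{s3}

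In this section we complete the classification. An index $i$ of a reduced system is {\it classical} if $\tq_{ij}=1$ for all $j$, including $j=i$. Otherwise it is {\it quantum}. The classical indices form the {\it classical part} $V'$ of $V$.

\subsection{The exceptional systems}

Let $V_1=\C[s]/(s^2)$, and let $V_2,V_3$ be points. Put $N_j=n_js$ on $V_1$, and
$$q_{11}=q_{22}=\tq_{12}=-1,\qquad\tq_{13}=1,\qquad q_{33}=\tq_{23}=\kappa.$$
The eight {\it exceptional} systems are given by the following values of $(n_j)$:
$$\begin{array}{l|lll}
V_3\hbox{ omitted}&(1,-1)&(0,1)&\\
\kappa=-1&(1,-1,0)&(0,1,-1)&(0,0,1)\\
\kappa=1&(1,-1,-1)&(0,1,-1)&(0,0,1)
\end{array}$$
The first three are $\mathfrak C_1$, $\mathfrak E_\star$ and $\mathfrak C_2$ of \cite{AAH}, and the last is $\mathfrak E_{\star,\infty}$ of \cite{AAM}.

\begin{Lemma}\label{exc} The exceptional systems have finite growth.
\end{Lemma}
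{\bf Proof.} Take orthogonal vectors $\varepsilon_1,\dots,\varepsilon_4$ with $(\varepsilon_a,\varepsilon_a)=\sigma_a=\pm1$, where $\sigma_1=1$ and $\sum\sigma_a=0$. Declare $\varepsilon_a$ odd if $\sigma_a=-1$. Put
$$\alpha_1=\varepsilon_1-\varepsilon_2,\qquad\alpha_2=\varepsilon_2-\varepsilon_3,\qquad\alpha_1'=\varepsilon_3-\varepsilon_4,$$
and let $\alpha_3$ be $\varepsilon_3+\varepsilon_4$ if $\kappa=-1$, and $2\varepsilon_4$ if $\kappa=1$. These are simple roots of $\osp(4|4)$. For generic $z$, the diagram with vertex labels $(-1)^{|\alpha|}z^{(\alpha,\alpha)/2}$ and edge labels $z^{(\alpha,\beta)}$ has a finite root system \cite{He09}.

Put $n_j=\frac12(\alpha_j,\alpha_1-\alpha_1')\in\Z$ and $Y=\left(\begin{smallmatrix}1&1\\0&z^{-2}\end{smallmatrix}\right)$. Let $g_j$ act on $V_1=\C^2$ by $\lambda_jY^{n_j}$, where $\lambda_1$ is the label of $\alpha_1$ and $\lambda_j=z^{(\alpha_j,\alpha_1)}$ for $j=2,3$. Put $q_{12}=q_{13}=q_{23}=1$, and take $q_{22},q_{32},q_{33}$ from the diagram.

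For generic $z$ the matrix $Y$ is diagonalizable, and we obtain the diagram above. At $z=-1$ we have $Y=e^s$, and the three choices of signs give the three entries in the row of $\kappa$. Apply Lemma \ref{lim}. The first row consists of subsystems of these. $\Box$

\subsection{Quantum blocks}

Let $V$ have finite growth, and write $\B(V)=T(V)/J$. The filtration $\fu^aV$ of $V$ generates a filtration of $\B(V)$. The associated graded algebra $R$ is a braided Hopf algebra with the same Hilbert series, and its braiding is the diagonal one given by $q$. We say that $\beta\in\N^I$ {\it occurs} $m$ times if the primitive elements of $R_\beta$ form a space of dimension $m$.

The graded algebra of the coradical filtration of $R$ contains the Nichols algebra of the primitive elements. Hence every finite part of their diagram has a finite root system, and Lemma \ref{diag} applies to it. In this subsection vertices, twins and neighbours refer to this diagram.

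\begin{Lemma}\label{occ}
{\rm(i)} If $\beta$ is minimal with $\dim\B(V)_\beta>\dim\B(\gr V)_\beta$, then $\beta$ occurs. In particular, $\alpha_i+\alpha_j$ occurs at least $\rk t_{ij}$ times if $i\ne j$ and $\tq_{ij}=1$.

{\rm(ii)} If the subsystem $V_S$ is classical, then $\beta\in\N^S$ occurs $\dim\n(V_S)_\beta$ times.

{\rm(iii)} Let $\theta$ be the full twist on $V^{\otimes m}$. Then $(\theta-1)J_m$ lies in the ideal generated by the relations of degree less than $m$.
\end{Lemma}
{\bf Proof.} For (i), the kernel of $R\to\B(\gr V)$ is primitive in a minimal degree. For (ii), the part of $R$ with degrees in $\N^S$ is, up to twist, the enveloping algebra of its primitive elements; compare Hilbert series by Theorem \ref{T1}. For (iii), an element of $J_m$ is primitive modulo that Hopf ideal. So it is fixed by the square of the antipode, which is $\theta$ (compare \cite{Fa}). $\Box$

Note that $\theta$ is the product of the operators $\tq\,e^t$ over all pairs of tensor factors.

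\begin{Proposition}\label{qb}
If a reduced system of finite growth has a quantum block $i$, then the connected component of $i$ is exceptional.
\end{Proposition}
{\bf Proof.} In steps (i)--(v) assume that $V_i=\C[s]/(s^2)$ and that all other indices are points. Write $N_\beta=n(\beta)s$ on $V_i$, so that $n\ne0$. The two vertices of degree $\alpha_i$ are twins, and Lemma \ref{diag} gives $q_{ii}\in\{-1,\omega\}$. Let $u,u'\in R$ be the classes of $1,s$. On $V_i^{\otimes m}$ write $s_a$ for $s$ in the $a$-th factor, and put $e=\sum s_a$. The filtration is by degree in the $s_a$, which we call the order.

(i) {\it $q_{ii}\ne\omega$.} Suppose that $q_{ii}=\omega$, and first that $n(\alpha_i)=1$. Work in $T(V_i)$. Here $J_2=0$, and $\theta$ equals $\exp(2e)$ in degree three and $\exp(3e)$ in degree four.

The leading term of an element of $J_3$ is killed by $e$, by Lemma \ref{occ}(iii). It also lies in the kernel of the symmetrizer of $\omega$ times the flip, which consists of the symmetric tensors. So $J_3\subseteq\C s_1s_2s_3$.

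If the primitive element $u'u^3-u^3u'$ were zero in $R$, some $y\in J_4$ would have leading term $s_1-s_4$. Then $(\theta-1)y$ would have the non-zero leading term $3e(s_1-s_4)$ of order two, contrary to Lemma \ref{occ}(iii). So $4\alpha_i$ occurs. It is a third twin labelled $\omega$, which is impossible. Since $s$ can be rescaled, this shows that $n(\alpha_i)=0$.

Thus $n(\alpha_j)\ne0$ for a point $j$. If $\tq_{ij}=1$, then $\alpha_i+\alpha_j$ occurs and is joined to the twins. Its label $\omega q_{jj}$ must be $-1$, and it is joined to $j$ by $q_{jj}^2=\omega$. Reflection at this vertex gives $j$ the label $1$ and keeps an edge at $j$, which is impossible.

If $\tq_{ij}\ne1$, then $q_{jj}=-1$ and $\tq_{ij}=\omega^2$. After reflection at $j$, the block has label $-1$, is joined to $j$ by $\omega$, and is not killed by its own operator. Twice its degree then occurs, by Lemma \ref{occ}(ii). This is a vertex labelled $1$ with an edge, again impossible.

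So $q_{ii}=-1$. By Lemma \ref{diag}(ii) the twins have a unique neighbour, a point $k$. Put $r=\tq_{ik}$ and $p=q_{kk}$. Call $j\notin\{i,k\}$ {\it special} if $n(\alpha_j)\ne0$.

(ii) {\it If $j$ is special, then the twins lie in a component $D_4$ with all labels $-1$. Its third end is $\alpha_j$, or else $j$ is an isolated vertex labelled $1$ and the third end is $\alpha_i+\alpha_j$.} Indeed $\alpha_i+\alpha_j$ occurs, with label $-q_{jj}$, and its $\tq$ with $j$ is $q_{jj}^2$. So $q_{jj}=\pm1$. If $q_{jj}=1$, then $j$ is isolated and $\alpha_i+\alpha_j$ is a third twin. If $q_{jj}=-1$, then $\alpha_i+\alpha_j$ is isolated. Hence $j$ is joined only to $k$, by $r^{-1}$, and reflection of the diagram at $j$ makes it a third twin. Now apply Lemma \ref{diag}(v). In particular there is at most one special index.

(iii) {\it $r=p=-1$.} Suppose that $r\ne-1$. There is no special index. Also $n(\alpha_i)=0$, since $2\alpha_i$ would have label $1$ and an edge $r^2$. Hence $n(\alpha_k)\ne0$. Recall that $(\ad x_k)^mV_i$ is isomorphic to the image on $V_i$ of
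$$(m)_p!\ \prod_{h=0}^{m-1}\bigl(1-p^h\,r\,e^{N_k}\bigr).$$
We use this with Lemma \ref{occ}(i) in the cases of Lemma \ref{diag}(iv). If $p=r^{-1}$, then $2\alpha_k+\alpha_i$ occurs and is a second neighbour of the twins. If $(r,p)=(\omega,-\omega)$, then $3\alpha_k+\alpha_i$ occurs, with label $1$ and an edge to $k$. If $(r,p)=(\omega,-1)$, then reflection at $k$ gives a block labelled $\omega$. All three are impossible. So $r=-1$, and then $p=-1$.

(iv) {\it Put $a=n(\alpha_i)$ and $b=n(\alpha_i+\alpha_k)$. Then $ab=0$.} Suppose not. The only relation of degree $2\alpha_i$ is $s_1s_2$, and there is none of degree $\alpha_i+\alpha_k$. In degree $2\alpha_i+\alpha_k$ we have $\theta=\exp(be)$.

The braided commutator of $u^2$ and $x_k$ is primitive in $R$. If it vanished, there would be a relation $y$ of order zero in this degree. Then $(\theta-1)y$ would have order exactly one, contrary to Lemma \ref{occ}(iii). So $2\alpha_i+\alpha_k$ occurs, and it is a second neighbour of the twins.

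(v) {\it The component of $i$ is exceptional.} If there is no special index and $k$ is joined to no other point, (iv) gives the first row of the table. If there is no special index and $k$ is joined to a point $j$, then $n(\alpha_j+\alpha_k)=b-a\ne0$. So $j$ becomes special after reflection at $k$. By (ii), $j$ is then the third end of a component $D_4$, both after and before the reflection.

In all remaining cases, therefore, the component consists of $i$, $k$ and a point $j$, with the scalars of the second or third row. Let $\gamma$ be the degree of the third twin, and put $d=n(\alpha_i+\alpha_k+\gamma)$. The table says precisely that exactly one of $a,b,d$ is non-zero. They do not all vanish, since they determine $n$.

Reflection at $k$ exchanges $a,b$ and fixes $d$. So by (iv) it suffices to show that $b=0$ and $a\ne0$ imply $n(\gamma)=0$. In the classical subsystem on $\{i,j\}$, the root $\alpha_i$ is odd and real. Hence $m=-2n(\alpha_j)/a$ lies in $2\N$. We use Lemmas \ref{roots}(ii) and \ref{occ}(ii).

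If $\gamma=\alpha_j$, then its reflection $\alpha_j+m\alpha_i$ occurs. This is a fourth twin unless $m=0$. If $\gamma=\alpha_i+\alpha_j$, then its reflection $\alpha_j+(m-1)\alpha_i$ occurs. This is a fourth twin unless $m=2$. In both cases $n(\gamma)=0$.

(vi) {\it The general case.} Degenerate $V_i$ to a block of dimension two and points, and all other blocks to points. If $\dim V_i\ge3$, there is a third twin $\gamma$ with $n(\gamma)=n(\alpha_i)$. Then $d=a+b$, contrary to (v). So every quantum block has dimension two.

The other indices of the exceptional component were already points, since the neighbour, the third twin and the special index are unique. Thus $V$ has an exceptional subsystem $V_S$ containing $i$. For $l\notin S$ we have $N_lV_i=0$ and $\tq_{lm}=1$ for all $m\in S$. It remains to exclude $N_mV_l\ne0$ for $m\in S$ and a block $l\notin S$.

Let $m$ be quantum. If $l$ were quantum, the result just proved for $l$ would put $m$ and $l$ in one component of the diagram, which is false. So $l$ is classical. Then $\alpha_m+\alpha_l$ occurs at least $\dim V_m$ times, with the same edges as $m$. Its label cannot be $1$, so it is a twin of $m$. For $m=k$ this gives a cycle of length four. Otherwise it gives four twins joined to $k$. Both are impossible, and in particular $t_{il}=0$.

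Finally let $m$ be the point labelled $1$. By Lemmas \ref{small}(iii) and \ref{occ}(ii), $\alpha_i+\alpha_m+\alpha_l$ occurs. It is a fourth neighbour of $k$, contrary to Lemma \ref{diag}(v). $\Box$

\subsection{The classification}

\begin{Theorem}\label{T3}
Let $V$ be a finite dimensional Yetter-Drinfeld module over an abelian group, written as a reduced system. Then $\GK\B(V)<\infty$ if and only if every connected component of $V$ is Hamiltonian, or is exceptional, or satisfies the following conditions.

{\rm(i)} Its classical part $V'$, possibly zero, is standard.

{\rm(ii)} Every quantum index $j$ is a point. If $N_jV_l\ne0$, then $l$ lies in an even summand of the matrix $A$ of $V'$, and $a_{lj}\in-\N$.

{\rm(iii)} Let $d_j$ be the dimension of the simple module of lowest weight $(a_{lj})_l$ over the semisimple Lie algebra of the even summands. Let $\widehat V$ be the diagonal braiding obtained by repeating each quantum point $j$ exactly $d_j$ times. Then $\widehat V$ has a finite root system, that is, its components appear in the list of \cite{He09}.

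For a component satisfying these conditions all $d_j\le3$, and the Gelfand--Kirillov dimension is $\dim\n(V')_{\bar0}+\GK\B(\widehat V)$.
\end{Theorem}
{\bf Proof.} Let $V$ be connected. By Lemma \ref{exc} and Proposition \ref{qb}, we may assume that all quantum indices are points. By Theorem \ref{T2}, we may assume that there is at least one. Twist so that $q_{ij}=q_{ji}=1$ for classical $i$ and quantum $j$. Let $V^0$ be the classical system obtained by setting $q_{jl}=1$ for all quantum $j,l$.

Apply (\ref{split}) to $V'$ inside $V$ and inside $V^0$. The spaces $W_j$ are the same in both cases. The braidings on $W_j\otimes W_l$ are $q_{jl}c_0$ and $c_0$, respectively. By Theorem \ref{T1}, $W_j$ has the graded dimension of the part of $\n(V^0)$ with degrees in $\alpha_j+\N^{I'}$, where $I'$ is the set of classical indices.

Let $R'$ be the part of $R$ with classical degrees. The space $\gr W_j$ consists of the coinvariants for $R\to R'$ in these degrees, by a count of dimensions. Since $R$ is generated in degree one, this space is $\ad R'(x_j)$. The square of the braiding of $R$ is trivial between a classical degree and any other degree. Hence
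\begin{equation}\label{prim}
\gr W_j\ \hbox{ consists of primitive elements.}
\end{equation}
This holds for both $V$ and $V^0$, without any assumption on growth.

Suppose that $V$ has finite growth. Then so does $V'$. An odd vector of $W_j$ would give, by (\ref{prim}), a vertex labelled $-q_{jj}$ with the same edges as $j$, and with $\tq=q_{jj}^2$ between the two. Then $q_{jj}=\pm1$. As $j$ is quantum it has an edge, and one of the two vertices is labelled $1$. This is impossible. So $W_j$ is purely even and gives $\dim W_j$ twins. By Lemma \ref{diag}(v), $\dim W_j\le3$.

By Lemma \ref{small}(i), $N_j$ kills all odd blocks. By Lemmas \ref{model}(iii) and \ref{basic}(iii), it also kills the even blocks in summands which are not even, and the even block of any Hamiltonian component of $V'$. Connectedness now excludes Hamiltonian components of $V'$. Together with $\dim W_j<\infty$, this proves (i) and (ii).

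Now assume (i) and (ii). Then $V^0$ is standard, and the quantum points lie in no cluster. For quantum $j$, the module $L_j$ of Lemma \ref{model} is the simple module in (iii), with the generators of all other blocks acting by zero. By (\ref{sum}) and Lemma \ref{model}(iii), $\dim W_j=d_j$, and $\n(V^0)$ has no root of degree at least two in the quantum points. If $V$ has finite growth, (\ref{prim}) therefore gives (iii).

It remains to compute the Hilbert series of $\B(W)$. For quantum $j\ne l$, the part of the Nichols algebra of $(W,c_0)$ of degree one in each of them has dimension
$$d_jd_l+\rk\bigl((1-c_0^2)|_{W_j\otimes W_l}\bigr).$$
By Theorem \ref{T1} for $V^0$, this dimension is $d_jd_l$. So $c_0^2=1$ on $W_j\otimes W_l$. Adding a second copy of the point $j$ to $V^0$ gives the same for $j=l$.

Thus $c_0$ defines an action of the symmetric group $S_m$ on $W^{\otimes m}$. Together with the projections onto the spaces $W_{j_1}\otimes\cdots\otimes W_{j_m}$, it makes $W^{\otimes m}$ a filtered module over a semisimple algebra, the crossed product of $S_m$ with the algebra of functions on words. This module is isomorphic to its associated graded module. By (\ref{prim}), $c_0$ induces the flip there.

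The quantum symmetrizer of the braiding $(q_{jl}c_0)$ is the action of an element of this crossed product. So its rank equals that of the quantum symmetrizer of $\widehat V$. Therefore
$$\B(V)\cong\B(\widehat V)\otimes U(\n(V'))$$
as graded spaces, with $\widehat V$ graded as $W$. This proves sufficiency and the formula. $\Box$

If $G$ is a finitely generated abelian group, then $\B(V)\#\C G$ has finite Gelfand--Kirillov dimension exactly when $\B(V)$ does. So Theorem \ref{T3} determines the one-type-co-path Hopf algebras of finite Gelfand--Kirillov dimension over $G$, for quivers with finitely many arrows at each vertex. It also shows that $\fu^3V=0$ whenever $V$ has finite growth.

\begin{Example}\label{ex1}\rm
(i) Let $A_1,\dots,A_m:T\to S$ be arbitrary linear maps. Take an odd space $V_0=T\oplus S$ and classical points $1,\dots,m$, with $N_0=0$ and $N_j=A_j$ on $V_0$. After reduction this system is standard. So the list contains all representations of the quiver with two vertices and $m$ parallel arrows, which is wild for $m\ge3$. This is why Definition \ref{std} gives conditions on the operators of the larger blocks instead of normal forms.

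(ii) Let $(b_{jk})$ be a symmetrized Cartan matrix of a simple Lie algebra of rank $m$. Take odd points $1,\dots,m$ and an odd block $V_0$ with basis $u,z_1,\dots,z_m,v$. Put $N_0=0$, $N_ju=z_j$, $N_jz_k=b_{jk}v$ and $N_jv=0$. This system is standard, with one cluster. For $\fsl_2$ it is $\mathfrak E_{3,-}$ of \cite{AAM}, and the same construction for $\osp(1|2)$, with an even point, gives $\mathfrak E_{3,+}$.
\end{Example}

\begin{Example}\label{ex2}\rm
Let $(a_{ij})$ be the Cartan matrix of $\fsl_3$. Let $g_i$ act on $V_j=\C^2$, of degree $g_j$, by
$$\begin{pmatrix}z&1\\0&z^{-1}\end{pmatrix}^{a_{ij}},\qquad i,j=1,2.$$
For generic $z$ the braiding is diagonal of Cartan type $A_2\times A_2$, with parameters $z^2$ and $z^{-2}$. At $z=1$ it is a sum of two linked Jordan blocks. So this sum has finite growth by Lemma \ref{lim}, as Theorem \ref{T2} predicts and contrary to \cite[Theorem 1.3.8]{AAH}.
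\end{Example}

\end{document}
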